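\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\title[The kinetic limit of cluster--cluster aggregation]{The kinetic limit of diffusion-limited cluster--cluster aggregation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

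\begin{document}

\begin{abstract}
We consider $N$ Brownian balls of diameter $1/N$ in the three-dimensional torus which stick rigidly to each other on contact, and thereby build ramified clusters. The diffusivity of a cluster may be any positive continuous function of its shape which does not increase when the cluster grows. For uniformly distributed initial positions, we prove that the empirical distribution of the clusters converges, for all times, to the solution of a Smoluchowski equation on the space of shapes. The collision kernel is given by the equilibrium measure of the Minkowski difference of the two colliding bodies. Nothing is assumed about the geometry of the clusters: we deduce from a Coulomb energy estimate that the large ones have negligible total capacity. We also treat non-uniform initial data and, for constant diffusivity, we prove that the ratio of mass to capacity of a typical cluster grows linearly in time.
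\end{abstract}
\maketitle

\section{Introduction}

We study the following model for the aggregation of colloids. At time zero, $N$ balls of diameter $\eps$, the \emph{monomers}, are scattered at random in the torus $\T=\R^3/\Z^3$. They perform independent Brownian motions until two of them touch. From then on these two are glued together and move as one rigid body, and the same happens whenever two such bodies, the \emph{clusters}, meet. A cluster of shape $A$ is translated with diffusivity $a(A)$ and does not rotate. This is the off-lattice form of diffusion-limited cluster--cluster aggregation, which was introduced by Meakin \cite{Meakin} and by Kolb, Botet and Jullien \cite{KBJ}.

We work in the kinetic regime $N\eps=1$, where the total capacity of the monomers is of order one. We show that, for uniform initial positions and $N\to\infty$, the number of clusters of each shape, divided by $N$, converges to the solution $g_t$ of
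\begin{equation}\label{hom}
\frac{d}{dt}\la\phi,g_t\ra=\frac12\iint\bigl(a(A)+a(B)\bigr)\int\bigl[\phi(A\oplus_zB)-\phi(A)-\phi(B)\bigr]\,e_{A,B}(dz)\,g_t(dA)\,g_t(dB).
\end{equation}
Here $\phi$ is a test function, $A\oplus_zB$ is the shape obtained by gluing $B+z$ to $A$, and $e_{A,B}$ is the equilibrium measure of the set of translations $z$ for which the two bodies intersect. For two monomers the total rate is $8\pi$, which is Smoluchowski's value \cite{Smol}.

\medskip

The main contribution of this paper is that \eqref{hom} is derived for all times, with no hypothesis on the shapes produced by the dynamics and no lower bound on the diffusivity of large clusters. The difficulty is that a cluster of $m$ monomers may be a chain of length $m$. The collision rate can thus grow linearly with the mass, which is the borderline for gelation, while the diffusivity tends to zero. One has to exclude that a few very large clusters affect the evolution of all the others.

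\medskip

In the physics literature, the model is usually described by a Smoluchowski equation for the masses alone, whose kernel is guessed from the fractal dimension of the clusters. The validity of this description has been investigated by scaling arguments and simulations, see \cite{Kolb,ZMM}. The rigorous derivations known to us concern particles without shape. Lang and Nguyen \cite{LN} treat spheres whose radius and diffusivity do not change in a collision, and Sznitman \cite{Sz} treats annihilating spheres. Hammond and Rezakhanlou \cite{HR} allow a mass-dependent diffusivity, for particles which react at a finite rate when they are close; see also \cite{YRH} and the survey \cite{Ham}. Norris \cite{No04} outlines a derivation for coalescing spheres with Einstein's diffusivity. For the lattice cluster--cluster model at fixed density, we are aware of the one-dimensional results in \cite{BPS}.

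The closest work is \cite{HR}. It is remarked there that the method extends to hard-core interactions, and to an interaction range $m^\chi$ with $\chi<1/(d-2)$ when the diffusivities are bounded above and below. Aggregates with a fractal structure, whose range may grow faster and which may gel, are mentioned as a problem for further study. In dimension $d=3$, chains have the excluded exponent $\chi=1$. Coagulation equations with general types, of which \eqref{hom} is an instance, were introduced by Norris \cite{No00,No14}. His bounds for the equation with diffusion require a total rate $K(A,B)\le w(A)w(B)$, where $w=a^{3/2}\phi(m)$ with $\phi$ sublinear. A straight chain meets monomers at a rate of order $m/\log m$, so this fails for $a=m^{-\gamma}$ and every $\gamma>0$.

\subsection{Main ideas and organisation of the paper}
Our strategy comes from the work of Giunti, H\"ofer and Vel\'azquez \cite{GHV} on the Poisson equation in randomly perforated domains. They split the holes into a good family, for which the oscillating test functions of Cioranescu and Murat \cite{CM} can be constructed, and a bad family of large or clustering holes. The geometry of the bad family is never resolved. By subadditivity, its capacity is bounded by the tail of a sum over single holes, and this tail is small under a moment assumption.

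We split the clusters in the same way. The good ones have at most $M$ monomers, and each pair of them gets an oscillating test function built from an exterior Dirichlet problem. The capacity of the bad ones is bounded by their total mass. In contrast with \cite{GHV}, the moment bound which makes this mass small cannot be assumed, because the clusters are created by the dynamics. We obtain it from the Coulomb energy of the monomers. Its expectation grows at most linearly in time, whatever the diffusivities are, whereas a \emph{connected} cluster of $m$ monomers has an energy of order at least $m\log m$.

Some further tools are adapted from earlier work. Two-body correctors in It\^o's formula and mass-weighted sums of Newtonian potentials are used in \cite{HR}. The monotonicity of $a^{3/2}$ times the heat kernel of diffusivity $a$ is used in \cite{HRmom,YRH,No14}. We need a matrix version of it, valid at collision times, in which one of the clusters may be arbitrarily slow. The principle that a solution with bounded second moment is the only solution goes back to \cite{No99}.

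\medskip

Section \ref{s.setting} contains the model and the results. In Section \ref{s.proof} we deduce the theorems from one key lemma, which is proved in Section \ref{s.key}. Section \ref{s.aux} collects auxiliary results on the particle system, on the exterior problem and on the limit equation. The appendix contains an inequality of Kato type.

\section{Setting and main results}\label{s.setting}

We write $\la\phi,\mu\ra=\int\phi\,d\mu$, $\|\mu\|$ for the total variation, $\bar B_r$ for the closed ball of radius $r$ about the origin, and $G(z)=1/(4\pi|z|)$. Let $F\subset\R^3$ be a finite union of closed balls, and let $\tau_F$ be its hitting time by a Brownian motion $W$. We use the following classical facts \cite[Chapter 3]{PS}. The equilibrium measure $e_F$ is carried by $\partial F$, has total mass $\Capa F$, and satisfies $G*e_F(z)=\PP_z(\tau_F<\infty)$. In particular $G*e_F=1$ on $F$. Moreover, for bounded continuous $\Psi$,
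\begin{equation}\label{harm}
\lim_{|z|\to\infty}G(z)^{-1}\,\E_z\bigl[\Psi(W_{\tau_F});\,\tau_F<\infty\bigr]=\int\Psi\,de_F .
\end{equation}

A \emph{shape} is a finite set $A\subset\R^3$ with barycentre $0$, whose points have mutual distances at least $1$, and which is connected when points at distance exactly $1$ are joined. It represents the body $A+\bar B_{1/2}$, and its mass is $m(A)=\#A$. The set $\cS_m$ of shapes of mass $m$ is compact for the Hausdorff distance. We denote by $\cS$ the disjoint union of the $\cS_m$, and by $\bullet=\{0\}$ the monomer. For a pair $A,B$ we abbreviate $m=m(A)$ and $m'=m(B)$, and we set
\[
\cO(A,B):=\{z:\dist(A,B+z)\le1\}=\bigcup_{p\in A,\,q\in B}(p-q+\bar B_1),\qquad e_{A,B}:=e_{\cO(A,B)} .
\]
A \emph{contact} is a triple $(A,B,z)$ with $\dist(A,B+z)=1$. For a contact, $A\oplus_zB\in\cS$ is the set $A\cup(B+z)$, shifted to have barycentre $0$.

\medskip

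Let $\eps=1/N$ with $N$ large. The particle system is specified as follows.
\begin{itemize}
\item The diffusivity $a:\cS\to(0,1]$ is continuous, $a(\bullet)=1$, and
\begin{equation}\label{mono}
a(A')\le a(A)\quad\text{whenever $A'$ contains a translate of $A$.}
\end{equation}
\item The initial centres $Y_1,\dots,Y_N\in\T$ of the monomers are independent with a probability density $f_0$ such that $\Lambda:=\|f_0\|_\infty<\infty$, conditioned on all mutual distances being larger than $\eps$. This event has probability $1-O(\Lambda/N)$. For large $N$, the initial law is therefore bounded by $2f_0^{\otimes N}$.
\item At each time the labels are partitioned into clusters $c\subset\{1,\dots,N\}$, initially singletons. Each cluster has a centre $X_c\in\T$ and a shape $A_c$, and $\{Y_i\}_{i\in c}=X_c+\eps A_c$. Given independent standard Brownian motions $W_1,\dots,W_N$, it moves by
\[
dY_i=dX_c=\sqrt{2a(A_c)}\,dW_{\min c},\qquad i\in c.
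\]
\item When monomers $i\in c$ and $j\in c'\ne c$ reach distance $\eps$, the two clusters are replaced by $c\cup c'$, with shape $A_c\oplus_zA_{c'}$. Here $\eps z$ is the lift to $\R^3$ of $X_{c'}-X_c$ for which $i$ and $j$ touch; if several pairs touch, we use the first one in a fixed order. We call this event a \emph{merger}. No monomer is displaced in it.
\end{itemize}
There are fewer than $N$ mergers. Almost surely they occur at distinct times, since the configurations in which two different pairs of clusters touch lie in finitely many submanifolds of codimension two, and these are polar. The right-continuous empirical measure
\[
\mu^N_t:=\frac1N\sum_c\delta_{(X_c(t),A_c(t))}
\]
takes values in the set $\cM$ of measures on $\T\times\cS$ with $\la m,\mu\ra\le1$. With the weak topology, $\cM$ is compact and metrizable.

\medskip

We turn to the limit equation. Let $\Gamma(A,B,dz):=(a(A)+a(B))\,e_{A,B}(dz)$, and let $K(A,B)$ be the total mass of this measure. Since $\cO(A,B)\subset\bar B_{m+m'-1}$, we have
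\begin{equation}\label{Kbound}
K(A,B)\le8\pi(m+m'-1)\le8\pi mm'.
\end{equation}
We identify a kernel $f(x,dA)$ with the measure $f(x,dA)\,dx$, and we define
\begin{gather*}
\la\varphi,Q^+(f,g)\ra:=\frac12\int_\T\iiint\varphi(x,A\oplus_zB)\,\Gamma(A,B,dz)\,f(x,dA)\,g(x,dB)\,dx,\\
L_f(x,A):=\int K(A,B)\,f(x,dB),\qquad Q(f):=Q^+(f,f)-L_ff .
\end{gather*}
The form $Q^+$ is symmetric. Let $S_t=e^{ta(A)\Delta_x}$, acting on functions and on measures on $\T\times\cS$. A \emph{solution} on $[0,T]$ is a measurable family of non-negative measures $\mu_t=f_t(x,dA)\,dx$ such that $\int_0^T\|L_{f_t}f_t\|\,dt<\infty$ and, for all $t\le T$,
\begin{equation}\label{mild}
\mu_t=S_t(f_0\,dx\otimes\delta_\bullet)+\int_0^tS_{t-s}Q(f_s)\,ds,\qquad\la m,\mu_t\ra=1 .
\end{equation}
Conservation of mass is thus part of the definition. We call a solution \emph{regular} if $\int m^2f_t(x,dA)$ is essentially bounded on $[0,T]\times\T$.

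\begin{thm}\label{t.main}
Under the assumptions above, the following holds.
\begin{itemize}
\item[(i)] Every subsequence of $\{\mu^N\}$ has a further subsequence which converges in law in the Skorokhod space $D([0,\infty);\cM)$. The limit is almost surely a solution on every interval $[0,T]$.
\item[(ii)] If $\mu$ is a regular solution on $[0,T]$, then it is the only solution on $[0,T]$, and for every bounded continuous $\varphi$
\[
\sup_{t\le T}|\la\varphi,\mu^N_t-\mu_t\ra|\to0\qquad\text{in probability as $N\to\infty$.}
\]
\item[(iii)] If $f_0\equiv1$, there is a regular solution for every $T$. It has the form $dx\otimes g_t$, where $g$ solves \eqref{hom} with $g_0=\delta_\bullet$ and has locally bounded moments of all orders. For general $f_0$, there is a regular solution for every $T$ if $a\equiv1$, and for $T<1/(32\pi\Lambda)$ in all cases.
\end{itemize}
\end{thm}

For non-uniform data and non-constant $a$, we do not prove uniqueness for large times; part (i) still holds for all times in that case.

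The kernel $\Gamma$ leads to explicit growth laws. To state them, let
\[
\capa(A):=\Capa(A+\bar B_{1/2}),\qquad\cE(A):=\sum_{p\ne q\in A}G(p-q).
\]

\begin{thm}\label{t.growth}
Let $f_0\equiv1$ and let $g$ be as in Theorem \ref{t.main}. Then
\begin{equation}\label{laws}
\frac d{dt}\la\cE,g_t\ra=2\la am,g_t\ra,\qquad\frac d{dt}\la\capa,g_t\ra\le-\la a\capa,g_t\ra\,\la\capa,g_t\ra .
\end{equation}
If $a\equiv1$, then with $s=t+\frac1{2\pi}$ and for every $\lambda\ge1$
\begin{equation}\label{scaling}
\frac1{2s}\le\la\capa,g_t\ra\le\frac1s,\qquad\int\1_{\{s/\lambda\,\le\,m/\capa\,\le\,\lambda s\}}\,m\,dg_t\ge1-\frac3\lambda .
\end{equation}
\end{thm}

The probability measure $m\,g_t$ is the limiting law of the cluster which contains a given monomer. Hence \eqref{scaling} proves the relation $\text{mass}\sim t\times\text{radius}$ predicted by scaling theory \cite{Kolb}, with the radius measured by the capacity. It does not determine the fractal dimension.

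\subsection{Some examples of diffusivities}
\begin{itemize}
\item[(a)] \emph{Power laws.} The choice $a=m^{-\gamma}$ with $\gamma\ge0$ is the usual one in simulations.
\item[(b)] \emph{The Stokes--Einstein law.} Approximating the hydrodynamic radius by the capacity, as in \cite{HD}, gives $a=2\pi/\capa$. This function is continuous by Lemma \ref{l.cell}.
\item[(c)] \emph{The inverse diameter} $a(A)=1/\operatorname{diam}(A+\bar B_{1/2})$.
\end{itemize}

\section{Proof of Theorems \ref{t.main} and \ref{t.growth}}\label{s.proof}

We record the mergers in the measure
\[
\cC^N:=\frac1N\sum_{(c,c')}\delta_{(t,X_c,A_c,A_{c'},z)} ,
\]
where the sum runs over the ordered pairs of merging clusters, $t$ is the time of the merger and $(A_c,A_{c'},z)$ is the contact. Each merger is counted twice, so that $\|\cC^N\|\le2$. Given $M\ge2$, we call a cluster \emph{good} if its mass is at most $M$, and \emph{bad} otherwise. For $\mu\in\cM$, we write $\nu^M$ for the $x$-marginal of $\1_{m\le M}\,\mu$.

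We say that $(\vartheta,\Psi)$ is a \emph{test pair} if $\vartheta\in C_c^\infty([0,\infty)\times\T)$ and $\Psi(A,B,z)$ is bounded, Lipschitz, and zero unless $m,m'\le M$ for some $M$. By Lemma \ref{l.cell}, the function
\[
k_\Psi(A,B):=\int\Psi(A,B,z)\,\Gamma(A,B,dz)
\]
is continuous. The theorem rests on the following statement.

\begin{lem}\label{l.key}
Let $T>0$ and $M\ge2$.
\begin{itemize}
\item[(H1)] The mass $\theta^N_M:=\la m\1_{m>M},\mu^N_T\ra$ of the bad clusters satisfies $\E\,\theta^N_M\le C(\Lambda+T)/\log M$, with an absolute constant $C$. Furthermore,
\[
\sup_{t\le T}\la m\1_{m>M},\mu^N_t\ra\le\theta^N_M,\qquad\cC^N(t\le T,\ m+m'>M)\le2\theta^N_M .
\]
\item[(H2)] For $\delta\in(0,1]$ and a constant $C$ independent of $\delta$,
\[
\limsup_{N\to\infty}\,\sup_{t\le T}\,\E\,(\nu^{N,M}_t\otimes\nu^{N,M}_t)(|x-x'|\le\delta)\le C\delta^3 .
\]
\item[(H3)] There is $\eta\in C_c^\infty(\R^3)$ with $\int\eta=1$ such that, for $\eta_\delta=\delta^{-3}\eta(\cdot/\delta)$ and every test pair, the functional
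\[
F_\delta(\mu,\cC):=\la\vartheta\Psi,\cC\ra-\int_0^\infty\!\!\iint\vartheta(t,x)\,k_\Psi(A,B)\,\eta_\delta(x'-x)\,\mu_t(dx,dA)\,\mu_t(dx',dB)\,dt
\]
satisfies $\lim_{\delta\downarrow0}\limsup_{N\to\infty}\E|F_\delta(\mu^N,\cC^N)|=0$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem \ref{t.main}]
\emph{Step 1. Compactness.} Let $\varphi=\vartheta(t,x)\phi(A)$, where $\vartheta$ is smooth and $\phi$ is continuous and vanishes for large $m$. It\^o's formula gives
\begin{equation}\label{ito}
\la\varphi(t),\mu^N_t\ra=\la\varphi(0),\mu^N_0\ra+\int_0^t\la\partial_s\varphi+a\Delta\varphi,\mu^N_s\ra\,ds+\int_{\{s\le t\}}D\varphi\,d\cC^N+\mathcal N_t+O(\eps).
\end{equation}
Here $D\varphi:=\frac12\varphi(s,x,A\oplus_zB)-\varphi(s,x,A)$, and $\mathcal N$ is a martingale with $\E\sup_{t\le T}\mathcal N_t^2\le C/N$. The term $O(\eps)$ appears because a new cluster in the support of $\phi$ has its centre within $C\eps$ of the two old centres.

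Let $\mathcal X$ be the Polish space of measurable maps $[0,\infty)\to\cM$, with the topology of convergence in measure on bounded intervals. The topology of $\cM$ is generated by countably many time-independent functions $\varphi$ as above. For each of them, \eqref{ito} shows that $\la\varphi,\mu^N_t\ra$ is the sum of a function of uniformly bounded variation on $[0,T]$ and an error which vanishes in probability. By Helly's theorem, $\{\mu^N\}$ is tight in $\mathcal X$. The measures $\cC^N$ lie in a vaguely compact set. We may therefore pass to a subsequence along which $(\mu^N,\cC^N)\to(\mu,\cC)$ in law, with $\|\cC\|\le2$.

\smallskip
\emph{Step 2. The collision measure.} Let $\zeta_\delta$ be a standard mollifier. By (H2), the expectation of $\int_0^T\|\zeta_\delta*\nu^M_t\|^2_{L^2}\,dt$ is bounded uniformly in $\delta$. By Fatou's lemma, almost surely $\nu^M\in L^2((0,T)\times\T)$ for all $M$ and $T$. In particular, $\mu_t=f_t(x,dA)\,dx$ for almost every $t$.

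We claim that, almost surely,
\begin{equation}\label{Flim}
\lim_{\delta\downarrow0}F_\delta(\mu,\cC)=\la\vartheta\Psi,\cC\ra-\int_0^\infty\!\!\int_\T\iint\vartheta\,k_\Psi\,f_t(x,dA)\,f_t(x,dB)\,dx\,dt .
\end{equation}
If $k_\Psi$ is replaced by a product $\phi(A)\phi'(B)$, this holds because convolution with $\eta_\delta$ converges to the identity in $L^2$. The general case follows from the Stone--Weierstrass theorem, since the quadratic term of $F_\delta$ is bounded by $C\|k_\Psi\|_\infty\|\nu^M\|_{L^2}^2$ uniformly in $\delta$.

The functional $F_\delta$ is bounded and continuous, so (H3) gives $\E|F_\delta(\mu,\cC)|\to0$. The right-hand side of \eqref{Flim} thus vanishes almost surely. Using countably many test pairs, we conclude that almost surely
\begin{equation}\label{Cident}
\cC=\Gamma(A,B,dz)\,f_t(x,dA)\,f_t(x,dB)\,dx\,dt .
\end{equation}
In particular, $\int_0^\infty\|L_{f_t}f_t\|\,dt\le2$.

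\smallskip
\emph{Step 3. The equation.} Take $\vartheta$ with compact support in \eqref{ito}, and $t$ large. The function $\1_{m+m'\le M}D\varphi$ is continuous with compact support. By (H1), replacing $D\varphi$ by it causes an error of expectation at most $C/\log M$. We let $N\to\infty$ and then $M\to\infty$. By the law of large numbers for $\mu^N_0$ and by \eqref{Cident}, almost surely
\[
\int_\T\varphi(0,x,\bullet)f_0\,dx+\int_0^\infty\bigl(\la\partial_s\varphi+a\Delta\varphi,\mu_s\ra+\la\varphi,Q(f_s)\ra\bigr)\,ds=0 .
\]
By density, this holds simultaneously for all compactly supported $\varphi$ whose derivatives in $(s,x)$ are continuous in $(s,x,A)$. We insert $\varphi(s)=\beta(s)S_{t-s}\psi$, with $\beta$ approximating $\1_{[0,t]}$, and obtain the first identity in \eqref{mild} for almost every $t$. Its right-hand side is continuous in $t$, and we use it to redefine $\mu_t$ on the exceptional set of times.

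By (H1), we have $\la m,\mu_t\ra=1$ for almost every $t$. Since $m\1_{m\le M}$ is subadditive, $\la m\1_{m\le M},\mu_t\ra$ is non-increasing in $t$, and hence so is $\la m,\mu_t\ra$. The mass is therefore equal to $1$ at all times, and $\mu$ is a solution.

\smallskip
\emph{Step 4. Uniformity in time.} Let $\omega_h(\cC)$ be the largest mass which $\cC$ gives to a set $\{t\in I,\ m+m'\le M\}$, where $I\subset[0,T]$ is a closed interval of length $h$. This functional is upper semicontinuous for the vague topology, and by \eqref{Cident} we have $\omega_h(\cC)\to0$ almost surely as $h\downarrow0$. For time-independent $\varphi$, formula \eqref{ito} yields
\[
\sup_{s,t\le T,\ |t-s|\le h}|\la\varphi,\mu^N_t-\mu^N_s\ra|\le C\bigl(h+\omega_h(\cC^N)+\theta^N_M+\eps\bigr)+2\sup_{t\le T}|\mathcal N_t| .
\]
The right-hand side vanishes in probability when we let $N\to\infty$, $h\downarrow0$ and $M\to\infty$, in this order. The subsequence is thus tight in $D([0,\infty);\cM)$ with continuous limit points, and these have the law of $\mu$. This proves (i).

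\smallskip
\emph{Step 5. Conclusion.} If there is a regular solution on $[0,T]$, then by Lemma \ref{l.unique} every limit point in (i) coincides with it on $[0,T]$. This gives (ii). Part (iii) follows from (i) and Lemma \ref{l.regular}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.growth}]
All moments of $g$ are locally bounded, so \eqref{hom} holds for measurable functions of polynomial growth in $m$. For $p\in A$ and $q\in B$ we have $p-q\in\cO(A,B)$, and hence $G*e_{A,B}(p-q)=1$. Therefore
\[
\int\bigl[\cE(A\oplus_zB)-\cE(A)-\cE(B)\bigr]e_{A,B}(dz)=2\sum_{p\in A,\,q\in B}\int G(p-q-z)\,e_{A,B}(dz)=2mm'.
\]
Since $\la m,g_t\ra=1$, this is the first relation in \eqref{laws}.

Let $F,F'$ be finite unions of closed balls. By the strong Markov property, the probability that a Brownian motion started at $z$ hits both sets is at least $\E_z[G*e_{F'}(W_{\tau_F});\tau_F<\infty]$. By \eqref{harm},
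\[
\Capa F+\Capa F'-\Capa(F\cup F')\ge\iint G(x-y)\,e_F(dx)\,e_{F'}(dy).
\]
We take $F=A+\bar B_{1/2}$ and $F'=B+z+\bar B_{1/2}$, and integrate against $e_{A,B}(dz)$. The difference of a point of $A+\bar B_{1/2}$ and a point of $B+\bar B_{1/2}$ lies in $\cO(A,B)$, so the right-hand side integrates to $\capa(A)\capa(B)$. This gives the second relation in \eqref{laws}.

Now let $a\equiv1$. Since $\capa(\bullet)=2\pi$, we find $\la\capa,g_t\ra\le1/s$ and $\la\cE,g_t\ra=2t$. A unit charge spread uniformly over the surface of each monomer of $A$ has total energy $\cE(A)+m/(2\pi)$. By the variational characterisation of the capacity, $m^2/\capa\le\cE+m/(2\pi)$, and so $\la m^2/\capa,g_t\ra\le2s$. The bounds \eqref{scaling} follow from the Cauchy--Schwarz inequality and from Markov's inequality for the measure $m\,g_t$.
\end{proof}

\section{Bad clusters and oscillating test functions (Proof of Lemma \ref{l.key})}\label{s.key}

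\subsection{The bad clusters}

\begin{proof}[Proof of (H1)]
Let $\mathcal G$ solve $-\Delta\mathcal G=\delta_0-1$ on $\T$. We choose the additive constant so that $\mathcal G(x)\ge1/(4\pi|x|)$, where $|x|$ is the distance to $0$ in $\T$. The Coulomb energy
\[
H_t:=\frac1{N^2}\sum_{i\ne j}\mathcal G(Y_i(t)-Y_j(t))
\]
is continuous in time, and $\E H_0\le C\Lambda$. If $i$ and $j$ are in the same cluster, their term is constant. If they are in different clusters $c$ and $c'$, it has drift $(a(A_c)+a(A_{c'}))\Delta\mathcal G\le2$. The martingale part is integrable because $|Y_i-Y_j|\ge\eps$. Hence $\E H_T\le C\Lambda+2T$.

Let $i$ belong to a cluster of mass $m$, and order the other monomers of this cluster by their graph distance from $i$. By connectedness, the $k$-th of them is within distance $k\eps$ of $Y_i$. It follows that
\[
\sum_{j\ne i}\mathcal G(Y_i-Y_j)\ge\frac N{4\pi}\sum_{k=1}^{m-1}\frac1k\ge\frac N{4\pi}\log m .
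\]
Summing over $i$, we obtain
\[
\E\la m\log m,\mu^N_T\ra\le4\pi(C\Lambda+2T),
\]
which implies the bound on $\E\,\theta^N_M$. A monomer which belongs to a bad cluster does so at all later times. Moreover, every merger up to time $T$ with $m+m'>M$ is part of the history of a cluster which is bad at time $T$, and a cluster of mass $m$ is built by $m-1$ mergers. These two remarks give the remaining inequalities.
\end{proof}

\subsection{The good clusters}
We use the weights
\[
\omega_{p,\delta}(y):=\1_{|y|\le\delta}\,\max(|y|,\eps)^{-p},\qquad y\in\T .
\]
Property (H2) is the case $p=0$ of \eqref{two} in Lemma \ref{l.density}, as the diagonal contributes at most $1/N$.

\begin{proof}[Proof of (H3)]
Fix a test pair, and let $T$ and $M$ be such that $\vartheta=0$ for $t\ge T$ and $\Psi=0$ unless $m,m'\le M$. Fix also $r\in[\frac12,1)$ and $\delta\in(0,\frac14)$, and let $N$ be large. Constants $C$ may depend on $\vartheta,\Psi,T,M,\Lambda$ and $a$, and constants $C_r$ also on $r$. They do not depend on $\delta$ or $N$.

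\smallskip
\emph{Step 1. Construction of the test functions.} The exterior of $\cO(A,B)$ may have cusps, so we shrink the obstacle slightly. For good shapes $A,B$, let $\cO^r$ be the union of the balls $p-q+\bar B_r$ with $p\in A$ and $q\in B$, and set
\[
u_{A,B}(z):=\E_z\bigl[\Psi(A,B,W_{\tau_{\cO^r}});\,\tau_{\cO^r}<\infty\bigr],\qquad\kappa_{A,B}:=\int\Psi(A,B,\cdot)\,de_{\cO^r}.
\]
Lemma \ref{l.cell} gives, for every contact $(A,B,z)$,
\begin{equation}\label{rerr}
|u_{A,B}(z)-\Psi(A,B,z)|+\bigl|(a(A)+a(B))\kappa_{A,B}-k_\Psi(A,B)\bigr|\le C\sqrt{1-r}.
\end{equation}
Let $\chi\in C_c^\infty(\R^3)$ be supported in the unit ball and equal to $1$ on $\bar B_{1/2}$. We put $\eta:=\Delta(\chi G)$ away from the origin and $\eta(0):=0$. Then $\eta$ is smooth, vanishes on $\bar B_{1/2}$, and has integral $1$. The oscillating test function is
\[
w_{A,B}(y):=\chi(y/\delta)\,u_{A,B}(y/\eps),
\]
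regarded as a function on $\T$. We set $w_{A,B}=0$ if $A$ or $B$ is bad.

If $\dist(A,B+y/\eps)\ge1$, then $y/\eps$ has distance at least $1-r$ from $\cO^r$. At such points, the interior gradient estimate for harmonic functions and \eqref{far} yield
\begin{equation}\label{wbounds}
|w_{A,B}|\le C\eps\,\omega_{1,\delta},\qquad|\nabla w_{A,B}|\le C_r\,\eps\,\omega_{2,\delta},\qquad|\Delta w_{A,B}-\eps\kappa_{A,B}\,\eta_\delta|\le C\eps^2\delta^{-4}.
\end{equation}
Since clusters do not overlap, these bounds apply to every term of
\[
Z_t:=\frac1N\sum_{c\ne c'}\vartheta(t,X_c)\,w_{A_c,A_{c'}}(X_{c'}-X_c).
\]
We have $Z_T=0$, and $\E|Z_0|\le C\delta^2$ by \eqref{two}. By It\^o's formula, $Z_T-Z_0$ is the sum of a drift, a martingale and the jumps at the mergers. We estimate these in turn. Primed sums run over distinct good clusters.

\smallskip
\emph{Step 2. The drift.} The pair $(c,c')$ contributes $1/N$ times
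\[
\bigl(a(A_c)+a(A_{c'})\bigr)\,\vartheta\,\Delta w+\bigl(\partial_t\vartheta+a(A_c)\Delta\vartheta\bigr)w-2a(A_c)\nabla\vartheta\cdot\nabla w .
\]
By \eqref{rerr}, \eqref{wbounds} and $\eps=1/N$, the total drift equals
\[
\frac1{N^2}{\sum_{c,c'}}'\vartheta(t,X_c)\,k_\Psi(A_c,A_{c'})\,\eta_\delta(X_{c'}-X_c)
\]
up to an error bounded by
\[
C\eps\delta^{-4}+\frac1{N^2}{\sum_{c,c'}}'\Bigl(C\sqrt{1-r}\,\delta^{-3}\omega_{0,\delta}+C_r\,\omega_{2,\delta}\Bigr)(X_{c'}-X_c).
\]
Since $\eta(0)=0$, the time integral of the main term is exactly the quadratic term of $F_\delta(\mu^N,\cC^N)$. By \eqref{two}, the error has expectation at most $C\eps\delta^{-4}+C\sqrt{1-r}+C_r\delta$.

\smallskip
\emph{Step 3. The martingale.} Its quadratic variation grows at the rate
\[
\sum_c2a(A_c)|\nabla_{X_c}Z|^2\le\frac{C_r}{N^4}{\sum_c}'\Bigl({\sum_{c'\ne c}}'\omega_{2,\delta}(X_{c'}-X_c)\Bigr)^2 .
\]
By \eqref{three}, this has expectation at most $C_r/N$.

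\smallskip
\emph{Step 4. The jumps.} When $c$ and $c'$ merge, the terms indexed by $(c,c')$ and $(c',c)$ disappear from $Z$. If both clusters are good, then $|X_{c'}-X_c|\le2M\eps$, so that the cut-off equals $1$. By \eqref{rerr}, these jumps add up to $-\la\vartheta\Psi,\cC^N\ra+O(\sqrt{1-r})$.

All other changes involve a third cluster $c''$, which is good. The terms pairing $c''$ with $c$ or $c'$ disappear, and they are non-zero only if $c$, respectively $c'$, is good. The terms pairing $c''$ with $c\cup c'$ appear. They are non-zero only if $c\cup c'$ is good, in which case $c$ is good and the new centre is within $2M\eps$ of $X_c$. By \eqref{wbounds}, the total of these changes is at most
\[
\frac C{N^2}\sum_{(c,c')}\sum_{c''}\omega_{1,2\delta}(X_{c''}-X_c),
\]
with sums as in \eqref{coll}. Its expectation is thus at most $C\delta^2$.

\smallskip
Collecting the estimates, we find
\[
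\limsup_{N\to\infty}\E|F_\delta(\mu^N,\cC^N)|\le C\sqrt{1-r}+C_r\delta .
\]
The left-hand side does not depend on $r$. We conclude by letting $\delta\downarrow0$ and then $r\uparrow1$.
\end{proof}

\section{Auxiliary results}\label{s.aux}

\begin{lem}\label{l.density}
Let $M\ge2$ and $T>0$. There is $C=C(M,T,\Lambda,a)$ such that, for $\delta\in(0,1]$, for $N$ large depending on $\delta$, and at every time $t\le T$,
\begin{gather}
\E{\sum_{c,c'}}'\omega_{p,\delta}(X_{c'}-X_c)\le CN^2\delta^{3-p},\qquad p=0,1,2,\label{two}\\
\E{\sum_c}'\Bigl({\sum_{c'\ne c}}'\omega_{2,\delta}(X_{c'}-X_c)\Bigr)^2\le CN^3.\label{three}
\end{gather}
Moreover,
\begin{equation}\label{coll}
\E\sum_{(c,c')}\sum_{c''}\omega_{1,\delta}(X_{c''}-X_c)\le CN^2\delta^2 .
\end{equation}
Here $(c,c')$ runs over the ordered pairs which merge up to time $T$, with $c$ good and $c'$ arbitrary, and $c''$ runs over the other good clusters present at the time of the merger.
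\end{lem}

\begin{lem}\label{l.cell}
Let $F\subset\bar B_{2M}$ be a finite union of closed balls with radii in $[\frac12,1]$, and let $\Psi:\R^3\to[-1,1]$ be $1$-Lipschitz. Set $u(z)=\E_z[\Psi(W_{\tau_F});\tau_F<\infty]$ and $\kappa=\int\Psi\,de_F$. Then, with $C=C(M)$,
\begin{gather}
|u(z)-\Psi(z)|\le C\dist(z,F)^{1/2}\qquad\text{for all }z,\label{near}\\
|u-\kappa G|(z)+|z|\,|\nabla(u-\kappa G)|(z)\le C|z|^{-2}\qquad\text{for }|z|\ge4M.\label{far}
\end{gather}
If $(F',\Psi')$ is a second such pair, and if the Hausdorff distance of $F,F'$ and $\|\Psi-\Psi'\|_\infty$ are at most $s\le1$, then $|\kappa-\kappa'|\le C\sqrt s$. In particular, $\Gamma(A,B,\cdot)$ is weakly continuous in $(A,B)$.
\end{lem}

\begin{lem}\label{l.unique}
If $g$ is a regular solution and $f$ is any solution on $[0,T]$, then $f=g$.
\end{lem}

\begin{lem}\label{l.regular}
\begin{itemize}
\item[(a)] Equation \eqref{hom} with $g_0=\delta_\bullet$ has a global solution with $\la m,g_t\ra=1$ and locally bounded moments of all orders. If $f_0\equiv1$, then $dx\otimes g_t$ is a regular solution on every $[0,T]$.
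\item[(b)] If $a\equiv1$, or if $T<1/(32\pi\Lambda)$, then every solution on $[0,T]$ is regular.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l.density}]
\emph{Step 1. A supermartingale.} Let $k\in\{1,2\}$ and fix distinct labels $j,i_1,\dots,i_k$. Let $\sigma$ be the first time at which two of them belong to the same cluster, and let $a_i(t)$ be the diffusivity of the cluster containing $i$. Up to time $\sigma$, the continuous process
\[
\xi:=(Y_{i_1}-Y_j,\dots,Y_{i_k}-Y_j)\in\T^k
\]
is a diffusion with covariance $2\Sigma_t\otimes I_3$, where $\Sigma_t$ is the $k\times k$ matrix with entries $a_{i_l}(t)\delta_{ll'}+a_j(t)$. This matrix is constant between mergers. By \eqref{mono}, it is non-increasing in $t$ as a quadratic form.

For a constant matrix $\Sigma$, let $P^\Sigma_v$ and $p^\Sigma_v$ be the corresponding heat semigroup and heat kernel on $\T^k$. The function
\[
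q(v,y,\Sigma):=(\det\Sigma)^{3/2}p^\Sigma_v(y)=(4\pi v)^{-3k/2}\sum_{n\in\Z^{3k}}\exp\Bigl(-\frac{(y+n)\cdot(\Sigma^{-1}\otimes I_3)(y+n)}{4v}\Bigr)
\]
is non-decreasing in $\Sigma$. Fix $v>0$ and $y\in\T^k$, and consider $R_t:=q(v-t,\xi_t-y,\Sigma_t)$ for $t<v$. Up to time $\sigma$, this process is a local martingale between mergers, and its jumps are non-positive. Thus $0\le R_{t-}\le R_0+\mathcal N_t$ for $t\le\sigma$, with a continuous local martingale $\mathcal N$ starting from $0$. By optional stopping and Fatou's lemma, every stopping time $\tau$ satisfies
\[
\E[R_{\tau-};\ \tau\le\sigma,\ \tau<v]\le\E R_0\le C .
\]
Here $R_{0-}:=R_0$, and the last bound holds because $\xi_0$ has a density bounded by $2\Lambda^k$.

Let $\mathcal A$ be the event that $\tau\le\sigma$ and that the clusters of $i_1,\dots,i_k$ are good just before $\tau$. Nothing is required of the cluster of $j$. On $\mathcal A$ we have $a_MI\le\Sigma_{\tau-}\le3I$, where $a_M>0$ is the minimum of $a$ over the good shapes. Integrating in $y$ against a Borel function $\Phi\ge0$, we obtain
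\begin{equation}\label{stopped}
\E\bigl[(P^{\Sigma_{\tau-}}_{v-\tau}\Phi)(\xi_\tau);\ \mathcal A,\ \tau<v\bigr]\le C\int_{\T^k}\Phi .
\end{equation}

\smallskip
\emph{Step 2. Fixed times.} We take $\tau=t$ and $\Phi$ continuous, and let $v\downarrow t$. This shows that the law of $\xi_t$, restricted to $\mathcal A$, has a density bounded by $C$. The centre of a good cluster is within $(M-1)\eps$ of each of its monomers, and
\begin{equation}\label{shift}
\omega_{p,\delta}(y)\le C\,\omega_{p,2\delta}(y')\qquad\text{if }|y-y'|\le2M\eps\le\delta .
\end{equation}
We may therefore bound sums over clusters by sums over labels. With $k=1$ this gives \eqref{two}, since $\int\omega_{p,2\delta}\le C\delta^{3-p}$ for $p\le2$. In \eqref{three}, the diagonal terms are bounded by $CN^2\int\omega_{4,2\delta}\le CN^3$. The remaining terms are bounded, with $k=2$, by $CN^3(\int\omega_{2,2\delta})^2\le CN^3$.

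\smallskip
\emph{Step 3. Collision times.} To each term of \eqref{coll} we associate labels $i_1\in c$ and $j\in c'$ which touch, and a label $i_2\in c''$. The merger then occurs at the time $\tau:=\sigma$ of this triple, so each triple accounts for at most one term. The event $\mathcal A$ holds, the first component of $\xi_\tau$ has length $\eps$, and the second one is within $(2M-1)\eps$ of $X_{c''}-X_c$. Let
\[
\Phi(y_1,y_2):=\eps^{-2}\,\1_{|y_1|\le2\eps}\,\omega_{1,2\delta}(y_2),\qquad\text{so that}\quad\int\Phi\le C\eps\delta^2 .
\]
For $s\le\eps^2$ and $\Sigma\le3I$, both components of the Gaussian increment of $P^\Sigma_s$ are shorter than $\eps$ with a probability bounded below by an absolute constant. Together with \eqref{shift}, this implies
\[
\omega_{1,\delta}(X_{c''}-X_c)\le C\int_0^{\eps^2}(P^{\Sigma_{\tau-}}_s\Phi)(\xi_\tau)\,ds\le C\int_0^{T+1}\1_{\tau<v}\,(P^{\Sigma_{\tau-}}_{v-\tau}\Phi)(\xi_\tau)\,dv .
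\]
By \eqref{stopped}, each triple contributes at most $C\eps\delta^2$ in expectation. There are fewer than $N^3$ triples, and \eqref{coll} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.cell}]
For \eqref{near}, we may assume that $d:=\dist(z,F)\in(0,\frac14]$. Then $F$ contains a ball of radius $\sqrt d$ at distance $d$ from $z$. A Brownian motion started at $z$ leaves the concentric ball of radius $2\sqrt d$ before hitting this ball with probability $2d/(\sqrt d+d)\le2\sqrt d$. On the complementary event it hits $F$ within distance $4\sqrt d$ of $z$. This proves \eqref{near}.

The function $u$ is harmonic for $|z|>2M$, is bounded by $1$ and vanishes at infinity. Its expansion in spherical harmonics gives \eqref{far}, the leading coefficient being identified by \eqref{harm}.

Finally, \eqref{near} implies $|u-u'|\le C\sqrt s$ on $F\cup F'$. By the maximum principle, $|u-u'|(z)\le C\sqrt s/|z|$ for $|z|\ge2M$, and we let $|z|\to\infty$.
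\end{proof}

\begin{proof}[Proof of Lemma \ref{l.unique}]
Let $h=g-f=h^+-h^-$ and $b=f\wedge g$, so that $g=b+h^+$ and $f=b+h^-$. Since both solutions conserve mass,
\[
y(t):=\la m,h^+_t\ra=\la m,h^-_t\ra\le1 .
\]
In the sense of measures,
\begin{align*}
Q^+(g,g)-Q^+(f,f)&\le Q^+(g,g)-Q^+(b,b)\le2Q^+(h^+,g),\\
L_ff-L_gg&=(L_f-L_g)\,b+L_fh^--L_gh^+\le L_{h^-}\,g-\lambda h ,
\end{align*}
where $\lambda:=L_g$ on the positive set of a Hahn decomposition of $h$, and $\lambda:=L_f$ on its complement. Note that $\lambda|h|\le L_gg+L_ff$.

The weight $w=m\1_{m\le M}$ is bounded and commutes with $S_t$. We may thus apply Lemma \ref{l.kato} to $wh$, and we obtain
\[
\la w,h^+_t\ra\le\int_0^t\la w,\,2Q^+(h^+,g)-L_gh^++L_{h^-}g\ra\,ds .
\]
Let $R$ be a bound for $\int m^2g_s(x,dA)$. We use $w(m+m')-w(m)\le m'$ and \eqref{Kbound} to estimate
\[
\la w,2Q^+(h^+,g)-L_gh^+\ra\le\int_\T\iint m'K(A,B)\,h^+(x,dA)\,g(x,dB)\,dx\le8\pi R\,y .
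\]
In the same way, $\la w,L_{h^-}g\ra\le8\pi R\,y$. Letting $M\to\infty$ gives $y(t)\le16\pi R\int_0^ty$, and so $y=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.regular}]
(a) We follow the usual truncation argument, cf.\ \cite{BC}. With $\Gamma$ replaced by $\1_{m+m'\le n}\Gamma$, equation \eqref{hom} is an ordinary differential equation with a quadratic right-hand side in the space of finite measures on $\{m\le n\}$. It preserves positivity and mass, and so has a global solution $g^n$. For integers $k\ge2$,
\[
(m+m')\bigl((m+m')^k-m^k-m'^k\bigr)\le C_k(m^km'+mm'^k).
\]
By \eqref{Kbound}, it follows that $\la m^k,g^n_t\ra\le e^{8\pi C_kt}$. Moreover $\|\partial_tg^n_t\|\le C$. By the Arzel\`a--Ascoli theorem, a subsequence converges weakly, locally uniformly in time. The moment bounds and the weak continuity of $\Gamma$ allow us to pass to the limit in the integrated equation and in the mass. The last claim holds because $S_t$ leaves measures of the form $dx\otimes\pi$ invariant.

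\smallskip
(b) Let $a\equiv1$, so that $S_t$ is the heat semigroup $P_t$. Testing \eqref{mild} with the subadditive function $m\1_{m\le M}$ and letting $M\to\infty$ gives $\int m\,f_t(\cdot,dA)\le P_tf_0\le\Lambda$. The first inequality is an equality, since both sides have integral $1$. We may therefore test \eqref{mild} with
\[
\phi_n(m):=m\min(m,n)=nm-m(n-m)_+ .
\]
For $m'\le m$ we have $\phi_n(m+m')-\phi_n(m)-\phi_n(m')\le2m'\min(m,n)$ and $K\le16\pi m$. Hence $v_n:=\int\phi_n\,f(\cdot,dA)\le n\Lambda$ satisfies
\[
v_n(t)\le\Lambda+32\pi\Lambda\int_0^tP_{t-s}v_n(s)\,ds .
\]
By Gronwall's lemma, $v_n(t)\le\Lambda e^{32\pi\Lambda t}$, and we let $n\to\infty$.

For general $a$, we define $\bar g_t$ on $\cS_1,\cS_2,\dots$ successively by $\bar g_t=\Lambda\delta_\bullet+\int_0^tQ^+(\bar g_s,\bar g_s)\,ds$. Dropping the loss term in \eqref{mild}, we find by induction on the mass that $\mu_t\le dx\otimes\bar g_t$. By \eqref{Kbound} and a second induction, $\bar g_t(\cS_m)\le c_m\Lambda(4\pi\Lambda t)^{m-1}$, where $c_1=1$ and $c_m=2\sum_{k=1}^{m-1}c_kc_{m-k}$. The numbers $2^{1-m}c_m$ are the Catalan numbers, so $c_m\le8^{m-1}$. Thus $\la m^2,\bar g_T\ra<\infty$ if $32\pi\Lambda T<1$.
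\end{proof}

\section{Appendix}

\subsection*{An inequality of Kato type for measures}
The following is a version of the classical contraction property of the heat equation in $L^1$.

\begin{lem}\label{l.kato}
Let $h_t=\int_0^tS_{t-s}r_s\,ds$, where $r_s$ are signed measures on $\T\times\cS$. Assume that $r_s\le q_s-\lambda_sh_s$ for measures $q_s\ge0$ and measurable functions $\lambda_s\ge0$, and that $\|r_s\|+\|q_s\|+\|\lambda_sh_s\|$ is integrable on $[0,T]$. Then
\[
\|h^+_t\|\le\int_0^t\bigl(\|q_s\|-\|\lambda_sh^+_s\|\bigr)\,ds,\qquad t\le T.
\]
\end{lem}

\begin{proof}
By the semigroup property and Fubini's theorem, for every $n>0$,
\[
h_t=\int_0^te^{-n(t-s)}S_{t-s}(r_s+nh_s)\,ds .
\]
The positive part of $r+nh$ is at most $q+(n-\lambda)_+h^++(\lambda-n)_+h^-$. This measure has mass $n\|h^+\|+\gamma_n$, where
\[
\gamma_n:=\|q\|-\|\lambda h^+\|+\|(\lambda-n)_+h\| .
\]
Since $S_t$ preserves positivity and mass,
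\[
\|h^+_t\|\le\zeta(t):=\int_0^te^{-n(t-s)}\bigl(n\|h^+_s\|+\gamma_n(s)\bigr)\,ds .
\]
Consequently $\zeta'=n(\|h^+\|-\zeta)+\gamma_n\le\gamma_n$, and $\|h^+_t\|\le\int_0^t\gamma_n$. We let $n\to\infty$ and use dominated convergence.
\end{proof}

\end{document}
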